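\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\NSW}{\mathrm{NSW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\bba}{\mathbf{a}}
\newcommand{\bbb}{\mathbf{b}}
\newcommand{\bbg}{\mathbf{g}}
\newcommand{\bbp}{\mathbf{p}}
\newcommand{\bbx}{\mathbf{x}}
\newcommand{\bby}{\mathbf{y}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}

\newtheorem{defn}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{The Optimal Speed of Distributed Updating in Fisher Markets}
\author{Claude}
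\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An equilibrium is a credible prediction only if the traders can reach it after a modest amount of interaction. In Fisher markets with CES utilities, Proportional Response needs a number of rounds that is logarithmic in the size of the market. This paper determines how many rounds are needed for the whole class of Eisenberg-Gale markets, in which the utilities are arbitrary concave homogeneous functions. With $n$ goods, many buyers and fixed accuracy, the answer is $\sqrt n$, up to logarithmic factors.

We show that a tatonnement in which the buyers adjust their orders gradually reaches an $\epsilon$-equilibrium in $\tilde O(\sqrt n/\epsilon^2)$ rounds and then stays at one, and that a variant has an empirical $\tilde O(\sqrt n/T)$ rate of convergence. Neither bound depends on the utilities, the budgets or the number of buyers. Conversely, every process needs $\tilde\Omega(\sqrt n)$ rounds, even if it has a central auctioneer and lets the buyers send arbitrary messages of polynomial length. More generally, with $m$ buyers, the best approximation to the optimal Nash Social Welfare attainable in $T$ rounds is $\tilde\Theta(1+\min\{m/T,\,n/T^2\})$.

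\smallskip
\noindent\textbf{Keywords.} Fisher market, tatonnement, Proportional Response, Bregman divergence, round complexity
\end{abstract}

\section{Introduction}\label{sec:intro}

Market equilibria are hard to compute in general (see, e.g.,~\cite{CPY17}), so an economy cannot be relied on to find one. Even where efficient algorithms exist, a second difficulty remains. Each trader knows only her own preferences, and any computation has to be carried out through repeated rounds of prices and orders. An equilibrium is a convincing prediction only if few such rounds are needed.

This paper concerns Fisher markets whose buyers have concave utility functions that are homogeneous of degree one. These \emph{Eisenberg-Gale markets} form a standard tractable class, as their equilibria are the optima of a convex program which maximizes the Nash Social Welfare~\cite{Eis61}. The class includes linear, Leontief, CES and nested CES utilities, as well as proportionally fair sharing of a network.

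CES markets are well understood. Building on~\cite{WZ07,Zha11,BDX11}, Cheung, Cole and Tao~\cite{CCT18} showed that Proportional Response, suitably generalized and damped, converges for every mixture of CES utilities. For fixed CES parameters, their bounds depend only logarithmically on the number $m$ of buyers and the number $n$ of goods. Much less is known for general Eisenberg-Gale markets. The best bound we know of that is independent of the utilities and of $m$ is nearly linear in $n$, and it applies only to time averages~\cite{FGKKS08}. One might hope that the right update rule would extend the logarithmic bounds to the whole class. Alternatively, the linear bound might be the truth.

We show that neither is the case. Up to logarithmic factors, the number of rounds needed is $\sqrt n$.

Our first set of results concerns a dynamic which we call \emph{Inertial Tatonnement}. Each seller adjusts her price according to the excess demand for her own good. Each buyer best responds, except that she dislikes changing her previous order. In every Eisenberg-Gale market, after $\tilde O(\sqrt n/\epsilon^2)$ rounds, the current prices and orders satisfy the equilibrium condition of every buyer and every good to within $\epsilon$. No smoothness or bound on elasticity is assumed. For time averages we obtain an $\tilde O(\sqrt n/T)$ rate.

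Next, we show that no process is substantially faster. We allow each buyer to send an arbitrary message of polynomial length in each round, let everyone read every message, and place no limit on computation. Even so, $\tilde\Omega(\sqrt n)$ rounds are needed to approximate the Eisenberg-Gale optimum within any constant factor, whether by an allocation or by prices. The bound is unconditional. In particular, no generalization of Proportional Response can retain its logarithmic bound throughout the class.

Inertial Tatonnement is an instance of a known primal-dual method~\cite{CP16}, but the usual analysis, through strong convexity of the entropy in the $\ell_1$ norm, loses a factor of $n$. We instead prove that along the trajectory no good is ever overdemanded by more than a factor of $\tilde O(\sqrt n)$, and that this permits much longer steps. For the lower bound, we construct markets with a chain of bottleneck goods. No buyer can recognize a bottleneck on her own, and each group of bottlenecks becomes visible only after the buyers have learned to avoid the previous group.

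\paragraph{Roadmap}
Section~\ref{sec:prelim} contains the definitions, Section~\ref{sec:results} the precise results, and Section~\ref{sec:related} a discussion of earlier work. Section~\ref{sec:demand} bounds the demand away from equilibrium, and Section~\ref{sec:conv} deduces the convergence of Inertial Tatonnement. The lower bound is proved in Section~\ref{sec:lower}. Sections~\ref{sec:other} and~\ref{sec:open} consider other measures of convergence and open problems.

\section{Notation and Definitions}\label{sec:prelim}

Vectors are written in bold, $\ln 0=-\infty$, and $a_+=\max\{a,0\}$. The symbols $\tilde O$, $\tilde\Omega$ and $\tilde\Theta$ hide polylogarithmic factors.

\paragraph{Fisher Market}
There are $n$ divisible goods, each in unit supply, and $m$ buyers. Buyer $i$ has a budget $e_i>0$, and money is scaled so that $\sum_i e_i=1$. In an \emph{Eisenberg-Gale market}, each utility function $u_i:\rr^n_+\to\rr_+$ is continuous, concave, homogeneous of degree one, and not identically zero. Such a function is nondecreasing, and is positive on strictly positive bundles. The best utility that buyer $i$ can afford at prices $\bbp$ is
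\[
v_i(\bbp)=\sup\{u_i(\bbx):\ \bbx\ge 0,\ \inner{\bbp}{\bbx}\le e_i\}.
\]
Given an allocation $\bbx=(\bbx_1,\dots,\bbx_m)$, we write $y_j=\sum_i x_{ij}$ for the total demand for good $j$. The allocation is \emph{feasible} if $y_j\le 1$ for all $j$.

\begin{defn}\label{def:eq}
The pair $(\bbp,\bbx)$ is an \emph{$\epsilon$-equilibrium} if
\begin{enumerate}[i.]
\item for every buyer $i$, $\inner{\bbp}{\bbx_i}\le(1+\epsilon)e_i$ and $u_i(\bbx_i)\ge(1-\epsilon)v_i(\bbp)$;
\item for every good $j$, $y_j\le 1+\epsilon$, and if $y_j<1-\epsilon$ then $p_j\le\epsilon/n$.
\end{enumerate}
\end{defn}
\noindent When $\epsilon=0$ this is a market equilibrium.

\paragraph{Resource allocation utilities}
Let $\mathcal S$ be a nonempty family of nonempty sets of goods. A buyer who obtains one unit of utility from each complete set has the utility function
\[
u(\bbx)=\max\Big\{\sum_{S\in\mathcal S}w_S:\ w_S\ge0\text{ for all }S,\ \sum_{S\ni j}w_S\le x_j\text{ for all }j\Big\}.
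\]
This is a linear function of Leontief functions, and it satisfies the above assumptions.

\paragraph{Nash Social Welfare}
The objectives of the Eisenberg-Gale program and of its dual, in multiplicative form, are
\[
\NSW(\bbx)=\prod_i u_i(\bbx_i)^{e_i}\qquad\text{and}\qquad V(\bbp)=\|\bbp\|_1\prod_i v_i(\bbp)^{e_i}\quad(\bbp\neq0).
\]
Note that $V$ is unchanged when $\bbp$ is scaled. Let $\OPT$ be the maximum of $\NSW$ over feasible allocations; it is attained at the market equilibria~\cite{Eis61}. For $\alpha\ge1$, an allocation is \emph{$\alpha$-optimal} if it is feasible and $\alpha\cdot\NSW(\bbx)\ge\OPT$. Prices are \emph{$\alpha$-optimal} if $V(\bbp)\le\alpha\cdot\OPT$.

\begin{lemma}\label{lem:duality}
Suppose that $y_j\le\lambda_1$ for all $j$, $\|\bbp\|_1\le\lambda_2$, and $v_i(\bbp)\le\lambda_3u_i(\bbx_i)$ for all $i$. Then $\bbx/\lambda_1$ and $\bbp$ are both $\lambda_1\lambda_2\lambda_3$-optimal.
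\end{lemma}
\begin{proof}
Let $\bbx'$ be feasible. By homogeneity, $u_i(\bbx'_i)\le v_i(\bbp)\inner{\bbp}{\bbx'_i}/e_i$. By the AM-GM inequality, $\prod_i(\inner{\bbp}{\bbx_i'}/e_i)^{e_i}\le\sum_i\inner{\bbp}{\bbx_i'}\le\|\bbp\|_1$. Hence
$\OPT\le V(\bbp)\le\lambda_1\lambda_2\lambda_3\NSW(\bbx/\lambda_1)\le\lambda_1\lambda_2\lambda_3\OPT$.
\end{proof}

For $\epsilon<1$, an $\epsilon$-equilibrium satisfies these conditions with $\lambda_1=1+\epsilon$, $\lambda_2=\frac{1+\epsilon}{1-\epsilon}+\epsilon$ and $\lambda_3=\frac1{1-\epsilon}$. So lower bounds for $\alpha$-optimality also apply to $\epsilon$-equilibria.

\paragraph{KL Divergence}
For $a\ge0$ and $b>0$, let $\KL(a\|b)=a\ln\frac ab-a+b$. For vectors we sum over the coordinates. We use the log-sum inequality $\KL(\bba\|\bbb)\ge\KL(\sum_ja_j\|\sum_jb_j)$, and the standard facts
\begin{align}
\KL(a\|b)&\ge\frac{(a-b)^2}{2\max\{a,b\}},\label{eq:quad}\\
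(b-a)\ln\frac bc&=\KL(a\|b)-\KL(a\|c)+\KL(b\|c).\label{eq:three}
\end{align}
By \eqref{eq:quad} and the Cauchy-Schwarz inequality, $\|\bba-\bbb\|_1^2\le2\KL(\bba\|\bbb)(\|\bba\|_1+\|\bba-\bbb\|_1)$, and so
\begin{equation}\label{eq:l1}
\|\bba-\bbb\|_1\le\sqrt{2\|\bba\|_1\KL(\bba\|\bbb)}+2\KL(\bba\|\bbb).
\end{equation}

\paragraph{Protocols}
To reason about all possible dynamics at once, we use the blackboard model, as in~\cite{DNO14}. Buyer $i$ knows $m$, $n$, $e_i$ and $u_i$. In each round, all the buyers simultaneously write $B$ bits each on a public board. A buyer's message is an arbitrary function of what she knows, of all the messages from earlier rounds, and of shared random coins. The contents of the board are called the \emph{transcript}. After the last round, the prices are determined by the transcript and the coins, and each buyer determines her own bundle from everything she knows. Sellers and auctioneers have no private information, so every buyer can simulate them.

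\section{Results}\label{sec:results}

\subsection{Inertial Tatonnement}

The dynamic has two parameters, a price floor $\kappa\in(0,\frac12]$ and a forgetting rate $\sigma$. We set
\[
L=\Big\lceil\ln\frac1\kappa\Big\rceil,\qquad\gamma=\frac1{32\sqrt{nL}},\qquad\eta=n\gamma,\qquad\text{and require}\quad0\le\sigma\le\frac1{32L}.
\]
Initially $p_j^0=\kappa$ and $x_{ij}^0=\kappa e_i$. Let $\Delta_j^t=y_j^t-y_j^{t-1}$, with $\Delta_j^0=0$. In round $t\ge1$, the seller of good $j$ forecasts her excess demand by extrapolation, and updates her price:
\begin{equation}\label{eq:seller}
z_j^t=y_j^{t-1}+(1-\sigma)\Delta_j^{t-1}-1+\zeta_j^t,\qquad
p_j^t=\max\Big\{\kappa,\ \kappa^\sigma(p_j^{t-1})^{1-\sigma}\exp(\gamma z_j^t)\Big\}.
\end{equation}
Here $\zeta_j^t$ is an arbitrary observation error, with $|\zeta_j^t|\le\delta\le\frac12$. It is included so that orders can be reported with finite precision. Each buyer then places the order
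\begin{equation}\label{eq:buyer}
\bbx_i^t=\arg\max_{\bbx\ge0}\Big\{e_i\ln u_i(\bbx)-\inner{\bbp^t}{\bbx}-\frac{1-\sigma}\eta\KL(\bbx\|\bbx_i^{t-1})-\frac\sigma\eta\KL(\bbx\|\bbx_i^0)\Big\}.
\end{equation}
Without the two divergence terms, the maximizers in \eqref{eq:buyer} would be exactly the buyer's demands. The first divergence is a cost of adjustment, and the second makes old habits fade. A seller observes only the total demand for her own good, and a buyer observes only the prices.

\begin{theorem}\label{thm:last}
There is an absolute constant $c$ such that the following holds. Let $0<\epsilon<1$, $\kappa=\frac\epsilon{2n}$, $\sigma=\frac{\gamma\epsilon^2}{16L}$, and $\delta\le\kappa^c$. Then, in every Eisenberg-Gale market, $(\bbp^t,\bbx^t)$ is an $\epsilon$-equilibrium for all
\[
t\ \ge\ \frac{c\sqrt n\,L^{5/2}}{\epsilon^2}.
\]
\end{theorem}

Without forgetting, we obtain an empirical $\tilde O(\sqrt n/T)$ rate. This bound is also informative when $T$ is smaller than $\sqrt n$.

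\begin{theorem}\label{thm:avg}
Let $T\ge1$, $\kappa=\frac1{2nT}$, $\sigma=0$, and $\delta\le\frac1{2T}$. Define
\[
\bar\bbx_i=\frac1T\sum_{t=1}^T\bbx_i^t,\qquad\hat p_j=\frac1T\Big(\frac{2L}\eta+\sum_{t=1}^Tp_j^t\Big),\qquad\lambda=1+\frac{6L}{\gamma T}=1+\frac{192\sqrt n\,L^{3/2}}T.
\]
Then, in every Eisenberg-Gale market,
\[
u_i(\bar\bbx_i)\ge v_i(\hat\bbp)\ \text{ for all }i,\qquad\|\hat\bbp\|_1\le\lambda,\qquad\sum_i\bar x_{ij}\le\lambda\ \text{ for all }j.
\]
Consequently, $\bar\bbx/\lambda$ and $\hat\bbp$ are $\lambda^2$-optimal.
\end{theorem}

\subsection{Arbitrary Protocols}

Could a different rule, or richer messages, do better? The next theorem shows that the gain is at most polylogarithmic.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds. Consider the markets with $n$ goods and $m$ buyers having equal budgets and resource allocation utilities. Suppose that a protocol with $T\ge1$ rounds and $B$-bit messages finds an $\alpha$-optimal allocation in each such market, with probability at least $\frac23$. Then
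\[
\alpha\ \ge\ \frac c{\ln^2(2mnB)}\cdot\min\Big\{\frac mT,\ \frac n{T^2}\Big\}.
\]
The same bound holds for protocols that find $\alpha$-optimal prices.
\end{theorem}

The message length enters only through its logarithm, so polynomially many rounds are needed even if messages have $2^{n^{0.49}}$ bits. The hard utilities have descriptions of length polynomial in $m$, $n$ and $B$, and a buyer's demand can be found by a shortest path computation. Their descriptions must of course be longer than $B$, as otherwise the buyers could announce them in one round.

Together with a standard protocol for markets with few buyers, given in Appendix~\ref{app:few}, these theorems yield matching bounds.

\begin{corollary}\label{cor:tight}
Consider protocols for Eisenberg-Gale markets whose messages have length polynomial in $m$ and $n$. Up to factors polylogarithmic in $m$ and $n$:
\begin{enumerate}[i.]
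\item for fixed $\epsilon\in(0,1)$ and $m\ge\sqrt n$, the number of rounds needed to find an $\epsilon$-equilibrium is $\sqrt n$;
\item for fixed $\alpha>1$, the number of rounds needed to find an $\alpha$-optimal allocation, or $\alpha$-optimal prices, is $\min\{m,\sqrt n\}$;
\item for $1\le T\le n$, the best $\alpha$ attainable in $T$ rounds is $1+\min\{m/T,\ n/T^2\}$.
\end{enumerate}
The upper bounds use messages of $O(n\log(2mn))$ bits.
\end{corollary}

\section{Related Work}\label{sec:related}

Proportional Response was analyzed by Wu and Zhang~\cite{WZ07} and Zhang~\cite{Zha11}. It was identified with mirror descent by Birnbaum et al.~\cite{BDX11} for linear utilities, and by Cheung et al.~\cite{CCT18} across the CES range; see also~\cite{CL26}. It was later extended to gross substitutes utilities~\cite{CCT25}. For CES markets, these results have a far better dependence on $n$ than ours. Theorem~\ref{thm:lower} shows that some restriction on the utilities is necessary for this.

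Beyond gross substitutes, tatonnement has been analyzed for complementary CES and Leontief utilities~\cite{CCD13}, for nested CES-Leontief utilities~\cite{ARY14}, and for homothetic utilities of bounded elasticity~\cite{GZG23}. The resulting bounds depend on parameters of the market. Closest to our upper bounds is the work of Fleischer et al.~\cite{FGKKS08}. They handle all homogeneous utilities, and show that time averages approach a weak form of approximate equilibrium in a number of rounds nearly linear in $n$.

The corresponding problem in optimization is block-angular resource sharing. In our notation, Grigoriadis and Khachiyan~\cite{GK96} showed that $\tilde O(\min\{m,n\})$ rounds suffice at fixed accuracy, and that this is nearly optimal within a class of price-directive methods; see also~\cite{PST95,KY15}. The responses in \eqref{eq:buyer} fall outside that class. Bienstock and Iyengar~\cite{BI06} used quadratically regularized responses to obtain a $1/\epsilon$ dependence, with a bound that grows polynomially with the number of variables. Explicitly listed packing programs can be solved in $\tilde O(1/\epsilon)$ iterations~\cite{DK26}. This is consistent with Theorem~\ref{thm:lower}, as our hard families $\mathcal S$, though succinct, contain exponentially many sets.

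Adjusting prices and quantities together goes back to Arrow, Hurwicz and Uzawa~\cite{AHU58}. Rules \eqref{eq:seller} and \eqref{eq:buyer} are the method of Chambolle and Pock~\cite{CP16} with KL divergences, and our potential function follows theirs. Comparing the coupling term directly with Bregman divergences is in the spirit of relative Lipschitzness~\cite{CST21}. Obtaining a linear rate from strong Bregman convexity on both sides of a saddle point is in the spirit of~\cite{CCT18}. What we add is the choice of step sizes, and the bounds in Section~\ref{sec:demand} which justify it.

Nisan and Segal~\cite{NS06} studied the total communication needed for efficient allocation. Dobzinski, Nisan and Oren~\cite{DNO14} began the study of the number of rounds, for matching markets and combinatorial auctions. The lower bounds in~\cite{DNO14,ANRW15,Ass17} are at most logarithmic. Our construction uses an idea from these papers, that a player cannot tell which of many parts of her input matters, together with pointer chasing~\cite{NW93}. Polynomial lower bounds on rounds are known for parallel convex optimization~\cite{Nem94,BJLLS19}, but only for algorithms that query an oracle, whereas our buyers know their entire utility functions. We are not aware of an earlier polynomial lower bound on the rounds needed by unrestricted protocols in Eisenberg-Gale markets.

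\section{Bounding the Demand Away from Equilibrium}\label{sec:demand}

The lemmas in this section hold for every admissible choice of $\kappa$, $\sigma$ and $\delta$. Let $H=8\sqrt{nL}$. We will use the relations
\[
H\ge8,\qquad\gamma H=\frac14,\qquad H=256L\eta,\qquad\eta\gamma=\frac1{1024L},\qquad\sigma\le\eta.
\]

\begin{lemma}\label{lem:foc}
For $t\ge1$, the order $\bbx_i^t$ is well defined and strictly positive. There is a vector $\bbg_i^t\ge0$ with $\inner{\bbg_i^t}{\bbx_i^t}=e_i$ such that
\begin{align}
e_i\ln u_i(\bbx)&\le e_i\ln u_i(\bbx_i^t)+\inner{\bbg_i^t}{\bbx-\bbx_i^t}\quad\text{for all }\bbx\ge0,\label{eq:super}\\
\eta(g_{ij}^t-p_j^t)&=(1-\sigma)\ln\frac{x_{ij}^t}{x_{ij}^{t-1}}+\sigma\ln\frac{x_{ij}^t}{x_{ij}^0}\quad\text{for all }j.\label{eq:foc}
\end{align}
\end{lemma}
\begin{proof}
The objective in \eqref{eq:buyer} is upper semicontinuous, is strictly concave where it is finite, and tends to $-\infty$ as $\|\bbx\|_1\to\infty$. So it has a unique maximizer. No coordinate of the maximizer is zero, because raising a coordinate does not lower $u_i$, while the divergences have slope $-\infty$ at zero. The optimality condition at an interior point says that the vector defined by \eqref{eq:foc} is a supergradient of $e_i\ln u_i$, which is \eqref{eq:super}. It is nonnegative since $u_i$ is nondecreasing. Setting $\bbx=w\bbx_i^t$ in \eqref{eq:super} gives $e_i\ln w\le(w-1)\inner{\bbg_i^t}{\bbx_i^t}$ for all $w>0$, so $\inner{\bbg_i^t}{\bbx_i^t}=e_i$.
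\end{proof}

Let $b_{ij}^t=g_{ij}^tx_{ij}^t$. For differentiable utilities, this is the spending that the Proportional Response rule of~\cite{CCT25} would prescribe to a buyer holding $\bbx_i^t$. Multiplying \eqref{eq:foc} by $x_{ij}^t$, and using $a\ln\frac ab=\KL(a\|b)+a-b$, gives
\begin{equation}\label{eq:flow-i}
x_{ij}^t+(1-\sigma)\KL(x_{ij}^t\|x_{ij}^{t-1})\ \le\ (1-\sigma)x_{ij}^{t-1}+\sigma\kappa e_i+\eta(b_{ij}^t-p_j^tx_{ij}^t).
\end{equation}
Let $b_j^t=\sum_ib_{ij}^t$ and $D_j^t=\sum_i\KL(x_{ij}^t\|x_{ij}^{t-1})$, with $D_j^0=0$. Note that $0\le b_{ij}^t\le e_i$ and $\sum_jb_j^t=1$. Summing \eqref{eq:flow-i} over $i$ yields
\begin{equation}\label{eq:flow}
y_j^t+(1-\sigma)D_j^t\ \le\ (1-\sigma)y_j^{t-1}+\sigma\kappa+\eta(b_j^t-p_j^ty_j^t).
\end{equation}
Thus demand can only build up gradually. This gives the seller time to react.

\begin{lemma}\label{lem:load}
For all $j$ and $t$, $\Delta_j^t\le2\eta$ and $y_j^t\le H$.
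\end{lemma}
\begin{proof}
We omit the index $j$. By \eqref{eq:flow}, $\Delta^t\le\sigma\kappa+\eta\le2\eta$.

Suppose that $t$ is the first round with $y^t>H$. In $32L$ rounds the demand rises by at most $64L\eta=H/4$. As $y^0=\kappa$, it follows that $t>32L$, and that $y^s\in[\frac34H,H]$ for $t-32L\le s<t$. So in each of the rounds $s=t-32L+1,\dots,t$,
\[
\gamma z^s\ \ge\ \gamma\Big(\frac{3H}4-\frac H4-\frac32\Big)\ \ge\ \frac{\gamma H}4=\frac1{16}.
\]
Let $w^s=\ln(p^s/\kappa)\ge0$. In these rounds, by \eqref{eq:seller} and because $\sigma L\le\frac1{32}$,
\[
w^s\ \ge\ (1-\sigma)w^{s-1}+\frac1{16}\ \ge\ \min\{w^{s-1},L\}+\frac1{32}.
\]
Hence $w^t\ge L$, which implies $p^t\ge1$. But then \eqref{eq:flow} gives $y^t\le H+\eta(1-H)<H$, a contradiction.
\end{proof}

The next lemma bounds the interaction between a change in price and a change in demand. It takes the place of the Lipschitz condition in the usual analysis.

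\begin{lemma}\label{lem:couple}
For all $j$, all $t\ge0$, and every $p>0$,
\[
(p-p_j^t)\,\Delta_j^t\ \le\ \frac3{4\gamma}\KL(p\|p_j^t)+\frac{1-\sigma}\eta D_j^t.
\]
\end{lemma}
\begin{proof}
We omit the index $j$, and assume $t\ge1$, as $\Delta^0=0$. If $p\ge2p^t$, then $\KL(p\|p^t)\ge(p-p^t)/4$ by \eqref{eq:quad}. So the left side is at most $8\eta\KL(p\|p^t)$, and $8\eta\le\frac3{4\gamma}$.

Now suppose that $p<2p^t$. By \eqref{eq:flow} and Lemma~\ref{lem:load}, $\eta p^sy^s\le H+\eta$ for all $s\ge1$, and this is clear for $s=0$. Also $\gamma z^t\le\gamma(H+2\eta)<\ln\frac43$, so $p^t\le\frac43p^{t-1}$. Let $P=\max\{p,p^t\}$ and $M=\max\{y^t,y^{t-1}\}$. Then
\[
\eta\gamma PM\ \le\ 2\cdot\frac43\cdot\gamma(H+\eta)\ <\ 0.7\ <\ \frac34(1-\sigma).
\]
Therefore, by the AM-GM inequality,
\[
(p-p^t)\Delta^t\ \le\ \frac3{4\gamma}\cdot\frac{(p-p^t)^2}{2P}+\frac{1-\sigma}\eta\cdot\frac{(\Delta^t)^2}{2M}.
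\]
The result follows from \eqref{eq:quad}, since $\KL(y^t\|y^{t-1})\le D^t$ by the log-sum inequality.
\end{proof}

\section{Convergence of Inertial Tatonnement}\label{sec:conv}

We will use the forecast in the form
\begin{equation}\label{eq:forecast}
z_j^t=y_j^t-1+\zeta_j^t-\Delta_j^t+(1-\sigma)\Delta_j^{t-1}.
\end{equation}

\paragraph{Time Averages}
When $\sigma=0$, each buyer and each good can be analyzed separately.

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
We begin with the buyers. By \eqref{eq:flow-i}, $x_{ij}^T/x_{ij}^0\le1+\eta T/\kappa\le(2nT)^2\le\exp(2L)$. So summing \eqref{eq:foc} over $t$ gives $\frac1T\sum_t\bbg_i^t\le\hat\bbp$. Averaging \eqref{eq:super} over $t$ and using concavity, we obtain
\[
e_i\ln u_i(\bbx)\ \le\ e_i\ln u_i(\bar\bbx_i)+\inner{\hat\bbp}{\bbx}-e_i\qquad\text{for all }\bbx\ge0.
\]
Thus $v_i(\hat\bbp)\le u_i(\bar\bbx_i)$.

Next, fix a good $j$ and omit its index. In each round, either $p^t=\kappa$ or $\ln(p^t/p^{t-1})=\gamma z^t$. So by \eqref{eq:three},
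\[
\gamma(p^t-\kappa)z^t=\KL(\kappa\|p^t)-\KL(\kappa\|p^{t-1})+\KL(p^t\|p^{t-1}).
\]
We substitute \eqref{eq:forecast} and sum over $t$, recalling that $p^0=\kappa$ and $\Delta^0=0$. This gives
\begin{align*}
\sum_{t=1}^T(p^t-\kappa)(1-\zeta^t)\ \le\ \sum_{t=1}^Tp^ty^t
&+\sum_{t=1}^{T-1}\Big[(p^{t+1}-p^t)\Delta^t-\frac1\gamma\KL(p^{t+1}\|p^t)\Big]\\
&+\Big[(\kappa-p^T)\Delta^T-\frac1\gamma\KL(\kappa\|p^T)\Big].
\end{align*}
By Lemma~\ref{lem:couple}, the bracket containing $\Delta^t$ is at most $D^t/\eta$. By \eqref{eq:flow}, $p^ty^t+D^t/\eta\le b^t-\Delta^t/\eta$. Hence, restoring the index,
\begin{equation}\label{eq:pricesum}
(1-\delta)\sum_{t=1}^T(p_j^t-\kappa)\ \le\ \sum_{t=1}^Tb_j^t+\frac\kappa\eta.
\end{equation}
Now sum over $j$. As $\sum_jb_j^t=1$, $\eta=n\gamma$ and $\frac1{1-\delta}\le1+\frac1T$,
\[
T\|\hat\bbp\|_1\ \le\ \frac{2L}\gamma+\frac12+\Big(1+\frac1T\Big)\Big(T+\frac\kappa\gamma\Big)\ \le\ T+\frac32+\frac{2L+1}\gamma\ \le\ \lambda T.
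\]

Finally, \eqref{eq:pricesum} also shows that $p_j^T/\kappa\le1+4nT^2+2/\eta\le\exp(2L)+65\sqrt L\le\exp(5L)$. By \eqref{eq:seller}, $\gamma\sum_tz_j^t\le\ln(p_j^T/\kappa)\le5L$. So, by \eqref{eq:forecast} and Lemma~\ref{lem:load},
\[
\sum_{t=1}^Ty_j^t\ \le\ T+\delta T+\Delta_j^T+\frac{5L}\gamma\ \le\ T+\frac12+2\eta+\frac{5L}\gamma\ \le\ \lambda T.
\]
The last claim of the theorem follows from Lemma~\ref{lem:duality}.
\end{proof}

\paragraph{Current Prices and Orders}
For the rest of this section the parameters are those of Theorem~\ref{thm:last}, so that $\sigma/\eta=\epsilon\kappa/(8L)$. We first identify the rest point of the dynamic. Let $\phi(y)=\kappa\exp\big(\frac\gamma\sigma(y-1)_+\big)$, and let $\bbx^*$ maximize
\[
\sum_i\Big[e_i\ln u_i(\bbx_i)-\frac\sigma\eta\KL(\bbx_i\|\bbx_i^0)\Big]-\sum_j\int_0^{y_j}\phi(y)\,dy
\]
over $\bbx\ge0$. Set $p_j^*=\phi(y_j^*)$. Exactly as in Lemma~\ref{lem:foc}, $\bbx^*$ exists and is strictly positive, and $e_i\ln u_i$ has a supergradient $\bbg_i^*\ge0$ at $\bbx_i^*$ with $\inner{\bbg_i^*}{\bbx_i^*}=e_i$ and
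\begin{equation}\label{eq:focstar}
\eta(g_{ij}^*-p_j^*)=\sigma\ln\frac{x_{ij}^*}{x_{ij}^0}.
\end{equation}

\begin{lemma}\label{lem:rest}
The pair $(\bbp^*,\bbx^*)$ has the following properties.
\begin{enumerate}[i.]
\item $x_{ij}^*\le e_i/\kappa$, $\ \bbg_i^*\le(1+\frac\epsilon4)\bbp^*$, and $\ln v_i(\bbp^*)\le\ln u_i(\bbx_i^*)+\frac\epsilon4$.
\item $\inner{\bbp^*}{\bbx_i^*}\le(1+\frac\epsilon4)e_i$.
\item $y_j^*\le1+\frac\epsilon4$, and $p_j^*=\kappa$ whenever $y_j^*\le1$. Also, $\|\bbp^*\|_1\le2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x_{ij}^*>x_{ij}^0$, then $g_{ij}^*>p_j^*\ge\kappa$ by \eqref{eq:focstar}. Since $g_{ij}^*x_{ij}^*\le e_i$, in all cases $x_{ij}^*\le e_i/\kappa$. So the logarithm in \eqref{eq:focstar} is at most $2L$, and $g_{ij}^*\le p_j^*+\epsilon\kappa/4\le(1+\frac\epsilon4)p_j^*$. The supergradient inequality, applied to any bundle affordable at $\bbp^*$, completes the proof of (i).

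For (ii), multiply \eqref{eq:focstar} by $x_{ij}^*$, use $a\ln\frac ab\ge-b$, and sum over $j$. This gives $\inner{\bbp^*}{\bbx_i^*}\le e_i+\frac\sigma\eta n\kappa e_i\le(1+\frac\epsilon4)e_i$.

By (ii), the prices of the goods with $y_j^*>1$ sum to at most $\frac54$. For each such good, $y_j^*-1=\frac\sigma\gamma\ln(p_j^*/\kappa)\le\frac{\epsilon^2(L+1)}{16L}\le\frac\epsilon4$. All the other goods have price $\kappa$, and $n\kappa\le\frac12$. This proves (iii).
\end{proof}

We measure the distance to the rest point by
\[
R^t=\frac1\eta\sum_i\KL(\bbx_i^*\|\bbx_i^t)+\frac1\gamma\KL(\bbp^*\|\bbp^t).
\]

\begin{lemma}\label{lem:linear}
If $\delta\le\sigma$, then $R^t\le4\exp(-\sigma t/2)R^0+16\delta/\sigma$ for all $t$.
\end{lemma}
\begin{proof}
For positive $a$, $b$ and $c$, identity \eqref{eq:three} and the bound $(b-a)\ln\frac ba\ge\KL(a\|b)$ give
\begin{equation}\label{eq:three-sigma}
(b-a)\Big[(1-\sigma)\ln\frac bc+\sigma\ln\frac ba\Big]\ \ge\ \KL(a\|b)-(1-\sigma)\KL(a\|c)+(1-\sigma)\KL(b\|c).
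\end{equation}
Subtract \eqref{eq:focstar} from \eqref{eq:foc}, multiply by $x_{ij}^t-x_{ij}^*$, and sum over $j$. By \eqref{eq:three-sigma},
\begin{align}
\frac1\eta\Big[\KL(\bbx_i^*\|\bbx_i^t)-(1-\sigma)\KL(\bbx_i^*\|\bbx_i^{t-1})&+(1-\sigma)\KL(\bbx_i^t\|\bbx_i^{t-1})\Big]+\inner{\bbp^t-\bbp^*}{\bbx_i^t-\bbx_i^*}\nonumber\\
&\le\ \inner{\bbg_i^t-\bbg_i^*}{\bbx_i^t-\bbx_i^*}\ \le\ 0,\label{eq:buyer-step}
\end{align}
where the last inequality holds because $\ln u_i$ is concave.

For the sellers, \eqref{eq:seller} and the definition of $\bbp^*$ can be written as
\[
(1-\sigma)\ln\frac{p_j^t}{p_j^{t-1}}+\sigma\ln\frac{p_j^t}\kappa=\gamma z_j^t+\nu_j^t\qquad\text{and}\qquad\sigma\ln\frac{p_j^*}\kappa=\gamma(y_j^*-1)+\nu_j^*.
\]
Here $\nu_j^t$ and $\nu_j^*$ are nonnegative, and each is zero unless the corresponding price equals $\kappa$. Hence $(\nu_j^t-\nu_j^*)(p_j^t-p_j^*)\le0$. Subtract the two equations, multiply by $p_j^t-p_j^*$, and sum over $j$. By \eqref{eq:forecast} and \eqref{eq:three-sigma},
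\begin{align}
\frac1\gamma\Big[\KL(\bbp^*\|\bbp^t)&-(1-\sigma)\KL(\bbp^*\|\bbp^{t-1})+(1-\sigma)\KL(\bbp^t\|\bbp^{t-1})\Big]\nonumber\\
&\le\ \inner{\bbp^t-\bbp^*}{\bby^t-\bby^*-\bD^t+(1-\sigma)\bD^{t-1}}+\delta\|\bbp^t-\bbp^*\|_1.\label{eq:seller-step}
\end{align}

Define the potential function
\[
\Phi^t=R^t+\inner{\bbp^t-\bbp^*}{\bD^t}+\frac{1-\sigma}\eta\sum_jD_j^t.
\]
Then $\Phi^0=R^0$, and Lemma~\ref{lem:couple} with $p=p_j^*$ shows that $\Phi^t\ge R^t/4$. Adding \eqref{eq:buyer-step}, for all $i$, to \eqref{eq:seller-step} yields
\[
\Phi^t\ \le\ (1-\sigma)\Big[R^{t-1}+\inner{\bbp^t-\bbp^*}{\bD^{t-1}}-\frac1\gamma\KL(\bbp^t\|\bbp^{t-1})\Big]+\delta\|\bbp^t-\bbp^*\|_1.
\]
By Lemma~\ref{lem:couple} for round $t-1$, with $p=p_j^t$, the bracket is at most $\Phi^{t-1}$. By \eqref{eq:l1} and $\|\bbp^*\|_1\le2$,
\[
\|\bbp^t-\bbp^*\|_1\le1+3\KL(\bbp^*\|\bbp^t)\le1+12\gamma\Phi^t\le1+\tfrac12\Phi^t.
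\]
As $\delta\le\sigma$, we obtain $(1-\frac\sigma2)\Phi^t\le(1-\sigma)\Phi^{t-1}+\delta$, and so $\Phi^t\le(1-\frac\sigma2)\Phi^{t-1}+2\delta$. The result follows by induction.
\end{proof}

It remains to deduce a guarantee for every buyer, however small her budget.

\begin{proof}[Proof of Theorem~\ref{thm:last}]
All the constants implied in this proof are absolute. Since $\kappa\le\frac12$, each of $n$, $L$, $\eta$, $1/\eta$, $1/\gamma$ and $1/\sigma$ is at most $\kappa^{-O(1)}$. In particular, $\delta\le\sigma$ if $c$ is large enough. By Lemma~\ref{lem:rest}, $x_{ij}^*/e_i$, $\KL(\bbx_i^*\|\bbx_i^0)/e_i$ and $R^0$ are also at most $\kappa^{-O(1)}$. So is $x_{ij}^t/e_i$, because \eqref{eq:flow-i} gives $x_{ij}^t\le e_i(\kappa+\eta/\sigma)$ by induction.

Call a quantity \emph{negligible} if its absolute value is at most $\kappa^{-O(1)}\big(\exp(-\Omega(\sigma t))+\delta^{\Omega(1)}\big)$ for all $t$. By Lemma~\ref{lem:linear} and \eqref{eq:l1}, $\|\bbp^t-\bbp^*\|_1$ is negligible. Let $k_i^t=\KL(\bbx_i^*\|\bbx_i^t)/e_i$. By \eqref{eq:buyer-step},
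\[
k_i^t\ \le\ (1-\sigma)k_i^{t-1}+\kappa^{-O(1)}\|\bbp^t-\bbp^*\|_1.
\]
Summing the resulting geometric series shows that $k_i^t$ is negligible. By \eqref{eq:l1}, so is $\|\bbx_i^t-\bbx_i^*\|_1/e_i$. Hence so are $y_j^t-y_j^*$ and $\big(\inner{\bbp^t}{\bbx_i^t}-\inner{\bbp^*}{\bbx_i^*}\big)/e_i$.

For the utilities, \eqref{eq:super} and the first inequality in \eqref{eq:buyer-step} give
\[
\ln\frac{u_i(\bbx_i^*)}{u_i(\bbx_i^t)}\ \le\ \frac{\inner{\bbg_i^t}{\bbx_i^*-\bbx_i^t}}{e_i}\ \le\ \frac{\inner{\bbg_i^*+\bbp^t-\bbp^*}{\bbx_i^*-\bbx_i^t}}{e_i}+\frac{k_i^{t-1}}\eta,
\]
and the right side is negligible. Also, as all prices are at least $\kappa$, $\bbp^*\le(1+\|\bbp^t-\bbp^*\|_1/\kappa)\,\bbp^t$. So $\ln\big(v_i(\bbp^t)/v_i(\bbp^*)\big)\le\|\bbp^t-\bbp^*\|_1/\kappa$, which is negligible too.

The bound on $t$ in the theorem says that $\sigma t\ge cL/512$, and $\delta\le\kappa^c$. So if $c$ is large enough, each of these negligible quantities is at most $\kappa/2\le\epsilon/4$. Lemma~\ref{lem:rest} now gives $\inner{\bbp^t}{\bbx_i^t}\le(1+\epsilon)e_i$, $\ u_i(\bbx_i^t)\ge\exp(-\epsilon)\,v_i(\bbp^t)$, and $y_j^t\le1+\epsilon$. Finally, if $y_j^t<1-\epsilon$ then $y_j^*<1$, so $p_j^*=\kappa$ and $p_j^t\le2\kappa=\epsilon/n$.
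\end{proof}

\section{Analysis of Arbitrary Protocols}\label{sec:lower}

We construct two distributions over markets whose optima are far apart, and show that $r$ rounds of communication do not suffice to tell them apart.

\paragraph{Goods and Utilities}
Let $r$, $d$ and $q$ be positive integers, and let $h=rd+1$, where $hq\le n$. There are $h$ \emph{pools} of goods: pool $(s,k)$ for each \emph{stage} $1\le s\le r$ and each $1\le k\le d$, and one final pool. Each pool has $q$ goods, numbered by $[q]=\{1,\dots,q\}$. Nobody wants the remaining $n-hq$ goods. Every budget is $1/m$.

A buyer's \emph{type} $\theta$ is a table with an entry $\theta[s,a]$ for each $1\le s\le r+1$ and each $a\in\{0,1\}^d$. For $s\le r$, the entry is a list of $d$ ordered pairs in $[q]^2$. The $k$th pair names two goods, possibly equal, in pool $(s,k)$. The entry $\theta[r+1,a]\in[q]$ names one good in the final pool.

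A \emph{plan} is a sequence $\bba=(a_1,\dots,a_r)$ of strings in $\{0,1\}^d$; we let $a_0$ be the all-zero string. At stage $s$ the plan consults the entry $\theta[s,a_{s-1}]$. It \emph{takes} one member of the $k$th pair, specified by the $k$th bit of $a_s$, and \emph{declines} the other. At the end it takes the good $\theta[r+1,a_r]$. So a plan takes one good from each pool, and its choices at one stage determine its options at the next. The buyer has the resource allocation utility whose sets are the sets of goods taken by her plans. A cheapest plan is a shortest path in a layered graph with vertices $(s,a)$.

\paragraph{The Distributions}
For $s\le r$, let $Y_s(\theta,\bba)\in[q]^d$ list the goods that $\bba$ declines at stage $s$, and let $Y_{r+1}(\theta,\bba)=\theta[r+1,a_r]$. Let $\mu$ be the uniform distribution on pairs $(\theta,\bba)$. Under $\mu$, the variables $Y_1,\dots,Y_{r+1}$ are independent and uniform even when $\bba$ is given, as they come from different entries of $\theta$. For a possible value $G=(G_1,\dots,G_{r+1})$ of $(Y_1,\dots,Y_{r+1})$, let
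\[
\mu_s^G=\mu(\,\cdot\mid Y_1=G_1,\dots,Y_s=G_s),\qquad0\le s\le r+1.
\]
In distribution $\calD_s$, we choose $G$ uniformly, and then draw a pair $(\theta_i,\bba_i)$ from $\mu_s^G$ independently for each buyer. The $h$ goods named by $G$ are the \emph{bottlenecks}, and $\bba_i$ is the \emph{secret plan} of buyer $i$. She is told only $\theta_i$.

\begin{lemma}\label{lem:gap}
Let $K=2m/q+\ln(100n)$.
\begin{enumerate}[i.]
\item Under $\calD_r$, with probability at least $0.99$, no good is taken by more than $K$ of the secret plans. In this case $\OPT\ge1/K$.
\item Under $\calD_{r+1}$, every feasible allocation has $\frac1m\sum_iu_i(\bbx_i)\le h/m$. In particular, $\OPT\le h/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under $\calD_r$, only declined entries are conditioned on. So the goods that the secret plans take from any one pool are independent and uniform. The number $N$ of secret plans taking a given good therefore satisfies $\EE[\exp(N)]\le\exp(2m/q)$, and $\Pr[N\ge K]\le\frac1{100n}$ by Markov's inequality. A union bound proves the first claim. Each buyer can then be given $1/K$ of every good in her secret plan.

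Under $\calD_{r+1}$, every plan of buyer $i$ takes a bottleneck. Indeed, the plan $\bba_i$ takes $G_{r+1}$. Any other plan has a first stage $s$ at which it differs from $\bba_i$. At this stage it consults the same entry as $\bba_i$, and takes a good that $\bba_i$ declines, which is one of the goods in $G_s$. The total supply of the bottlenecks is $h$, so $\sum_iu_i(\bbx_i)\le h$. The bound on $\OPT$ follows from the AM-GM inequality.
\end{proof}

\paragraph{One Stage per Round}
In the first round the buyers can discover $G_1$, by comparing their first entries. Until they have done so, a buyer does not know which of her $2^d$ entries for stage 2 contains $G_2$, and a message can say little about most of them. The next lemma shows that the same holds at every stage.

\begin{lemma}\label{lem:indist}
Suppose that $2^d\ge10^7m^3r^5B$. For every deterministic protocol with $r$ rounds and $B$-bit messages, and every event $F$ determined by the transcript, $\calD_{r+1}(F)\ge\calD_r(F)-\frac1{10}$.
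\end{lemma}

We need some notation. Let $\Pi_s$ be the transcript of the first $s$ rounds. For a value $\pi$ of $\Pi_s$, let $A_i(\pi)$ be the set of types for which buyer $i$, on seeing the earlier rounds of $\pi$, would write in each round the message that $\pi$ attributes to her. Then $\Pi_s=\pi$ if and only if $\theta_i\in A_i(\pi)$ for all $i$. As messages are written simultaneously, $A_i(\Pi_s)$ is determined by $\theta_i$ and $\Pi_{s-1}$. For $0\le s\le r$, define the likelihood ratio
\[
f_{i,s}=\frac{\mu_{s+1}^G(A_i(\Pi_s))}{\mu_s^G(A_i(\Pi_s))}.
\]
It is a function of $(G,\Pi_s)$. Its denominator is positive almost surely whenever buyer $i$ is drawn from $\mu_s^G$ or from $\mu_{s+1}^G$.

For $1\le s\le r$, let $\calH_{i,s}$ be the hybrid distribution in which $G$ is uniform, buyer $i$ is drawn from $\mu_s^G$, and the other buyers are drawn from $\mu_{s-1}^G$, all independently given $G$. Below, $I$ denotes mutual information in nats; see~\cite{CT06} for its basic properties.

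\begin{lemma}\label{lem:hybrid}
Under $\calH_{i,s}$, $\ \EE|f_{i,s}-1|\le\sqrt{2mrB/2^d}$.
\end{lemma}
\begin{proof}
Let $Y=Y_{s+1}(\theta_i,\bba_i)$, let $\mathcal Y$ be its range, and let $Z=(G_1,\dots,G_s,\Pi_s)$. Under $\mu_s^G$ the variable $Y$ is uniform, so by Bayes' rule,
\[
f_{i,s}=|\mathcal Y|\cdot\mu_s^G\big(Y=G_{s+1}\mid A_i(\Pi_s)\big).
\]
The buyers are independent given $G_1,\dots,G_s$, so the distribution of $(\theta_i,\bba_i)$ given $Z$ is $\mu_s^G(\,\cdot\mid A_i(\Pi_s))$. Moreover, $G_{s+1}$ is uniform and independent of $Z$. By Pinsker's and Jensen's inequalities,
\[
\EE|f_{i,s}-1|=\EE\sum_{y\in\mathcal Y}\Big|\Pr[Y=y\mid Z]-\frac1{|\mathcal Y|}\Big|\ \le\ \sqrt{2I(Y;Z)}.
\]

To bound $I(Y;Z)$, we generate $\calH_{i,s}$ in a different order. Draw $(\theta_i,\bba_i)$ from $\mu$, set $G_t=Y_t(\theta_i,\bba_i)$ for $t\le s$, and then draw the other buyers from $\mu_{s-1}^G$. Let $W$ consist of the entries of $\theta_i$ for stages $1,\dots,s$, together with $a_{i,1},\dots,a_{i,s-1}$. Let $U=(a_{i,s},\dots,a_{i,r})$, and let $X_a=\theta_i[s+1,a]$. We make three observations.
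\begin{itemize}
\item The other buyers depend on buyer $i$ only through $G_1,\dots,G_{s-1}$, which are determined by $W$. Hence $U$ is uniform and independent of the tuple consisting of $W$ and all the types. This tuple determines $\Pi_s$.
\item Given $W$ and $U$, the $X_a$ are independent and uniform, and $Y$ is a uniformly distributed function of $X_{a_{i,s}}$.
\item $Z$ is determined by $W$, $U$ and $\Pi_s$.
\end{itemize}
It follows that
\begin{align*}
I(Y;Z)\le I(Y;W,U,\Pi_s)=I(Y;\Pi_s\mid W,U)&\le I(X_{a_{i,s}};\Pi_s\mid W,U)\\
&=2^{-d}\sum_aI(X_a;\Pi_s\mid W)\le2^{-d}I\big((X_a)_a;\Pi_s\mid W\big).
\end{align*}
The last inequality uses the independence of the $X_a$ given $W$. As $\Pi_s$ has at most $mrB$ bits, $I(Y;Z)\le mrB/2^d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indist}]
Let $\beta=\frac1{30r}$. By the assumption on $d$, the bound in Lemma~\ref{lem:hybrid} is at most $\frac{\beta^2}{2m}$. Let $E_s$ be the event that $\sum_i|f_{i,s}-1|\le\beta$, and let $\xi_s=1-\calD_s(E_s)$. Note that $\xi_0=0$. On $E_s$, the product of the $f_{i,s}$ over any set of buyers lies in $[1-\beta,2]$.

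The probability of a value of $(G,\Pi_s)$ under $\calD_{s+1}$ is $\prod_if_{i,s}$ times its probability under $\calD_s$. So for every event $F$ determined by $(G,\Pi_s)$,
\begin{equation}\label{eq:transfer}
\calD_{s+1}(F)\ \ge\ \calD_s(F\cap E_s)-\beta.
\end{equation}
Now let $1\le s\le r$. By \eqref{eq:transfer}, $E_{s-1}$ fails under $\calD_s$ with probability at most $\xi_{s-1}+\beta$. So by Markov's inequality,
\begin{equation}\label{eq:xi}
\xi_s\ \le\ \xi_{s-1}+\beta+\frac1\beta\sum_i\EE_{\calD_s}\big[\mathbf 1_{E_{s-1}}|f_{i,s}-1|\big].
\end{equation}
The $i$th random variable in this sum is a function of $(G,\theta_i,\Pi_{s-1})$. Under $\calD_s$, a value $(G,\theta,\pi)$ of this triple has probability
\[
\Pr[G]\cdot\mu_s^G(\theta)\cdot\mathbf 1_{\theta\in A_i(\pi)}\cdot\prod_{k\ne i}\mu_s^G(A_k(\pi)).
\]
This is $\prod_{k\ne i}f_{k,s-1}$ times its probability under $\calH_{i,s}$, and on $E_{s-1}$ this factor is at most $2$. By Lemma~\ref{lem:hybrid}, each expectation in \eqref{eq:xi} is therefore at most $\beta^2/m$. So $\xi_s\le\xi_{s-1}+2\beta$, and $\xi_r\le2r\beta$. Applying \eqref{eq:transfer} with $s=r$ gives $\calD_{r+1}(F)\ge\calD_r(F)-3r\beta$, as required.
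\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\Lambda=\ln(2mnB)$. We may assume that $T\le n$, since otherwise, for small $c$, the bound follows from $\alpha\ge1$. Set
\[
r=T+1,\qquad B'=B+\lceil\log_2(m+2)\rceil,\qquad d=\lceil\log_2(10^7m^3r^5B')\rceil.
\]
Then $h=rd+1=O(T\Lambda)$. For the same reason as before, we may assume that $h\le n$. Let $q=\lfloor n/h\rfloor\ge\frac n{2h}$. It suffices to show that $\alpha\ge\frac m{2hK}$, because
\[
\frac m{2hK}\ \ge\ \min\Big\{\frac n{16h^2},\ \frac m{4h\ln(100n)}\Big\}.
\]
So suppose that $\alpha<\frac m{2hK}$.

If each buyer holds a number $w_i\ge0$, and $\tau>0$ is known, then one further round distinguishes the case that the average of the $w_i$ is at most $\tau$ from the case that it exceeds $2\tau$. Each buyer writes $\min\{\lfloor w_i/\tau\rfloor,m+1\}$. The sum of these numbers is at most $m$ in the first case, and exceeds $m$ in the second.

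If the protocol finds allocations, we append this test with $w_i=u_i(\bbx_i)$ and $\tau=h/m$. Suppose that the protocol succeeds. Under $\calD_{r+1}$, the average is at most $\tau$ by Lemma~\ref{lem:gap}(ii). Under $\calD_r$, on the event in Lemma~\ref{lem:gap}(i), it is at least $\NSW(\bbx)\ge\frac1{\alpha K}>2\tau$.

If the protocol finds prices, we scale them so that $\|\bbp\|_1=1$, let $w_i$ be the cost of buyer $i$'s cheapest plan, and set $\tau=K/m$. Note that $v_i(\bbp)=\frac1{mw_i}$. Again suppose that the protocol succeeds. Under $\calD_r$, on the event in Lemma~\ref{lem:gap}(i), the secret plans cost at most $K$ in total, so the average is at most $\tau$. Under $\calD_{r+1}$, we have $V(\bbp)\le\alpha h/m$. So the geometric mean of the $w_i$, and hence their average, is at least $\frac1{\alpha h}>2\tau$.

In either case we have a protocol with $r$ rounds and $B'$-bit messages which declares that the distribution is $\calD_r$ with probability at least $0.66$ under $\calD_r$, and at most $\frac13$ under $\calD_{r+1}$. For some fixed value of the coins, these two probabilities still differ by more than $0.3$. This contradicts Lemma~\ref{lem:indist}.
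\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The lower bounds follow from Theorem~\ref{thm:lower} and the remark after Lemma~\ref{lem:duality}. To run Inertial Tatonnement as a protocol, each buyer keeps her exact order, and writes each of its coordinates to within $\frac\delta{3m}$. Everyone computes the prices from the reported orders, so $|\zeta_j^t|\le\delta$. As $x_{ij}^t\le H$ by Lemma~\ref{lem:load}, messages of $O(n\log(mH/\delta))$ bits suffice. The upper bound in (i) is now Theorem~\ref{thm:last}. Those in (ii) and (iii) follow by using the better of Theorem~\ref{thm:avg} and Lemma~\ref{lem:few}.
\end{proof}

\section{Other Measures of Convergence}\label{sec:other}

Rates are often stated in terms of the Eisenberg-Gale objective $\Psi=\sum_ie_i\ln u_i=\ln\NSW$. In these terms, Theorem~\ref{thm:avg} gives a gap of at most $2\ln\lambda=O(\sqrt n\,\ln^{3/2}(2nT)/T)$. By Theorem~\ref{thm:lower}, when $m\ge\sqrt n$, no protocol with messages of polynomial length can guarantee a gap of $1$ in fewer than $\tilde\Omega(\sqrt n)$ rounds. This applies equally to last iterates, to averages, and to any other way of forming the output.

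Away from equilibrium, rule \eqref{eq:buyer} lets a buyer's spending in a single round differ from her budget. Her cumulative spending is controlled at all times, however. Summing \eqref{eq:flow-i} over the goods and the rounds gives
\[
\sum_{s=1}^t\inner{\bbp^s}{\bbx_i^s}\ \le\ e_i\Big(t+\frac\kappa\gamma(1+\sigma t)\Big).
\]

\section{Open Problems}\label{sec:open}

Our bounds are tight in the size of the market, but we have not shown that the dependence on $\epsilon$ is optimal. In particular, it would be interesting to know whether the factor $1/\epsilon^2$ in Theorem~\ref{thm:last} can be reduced to $1/\epsilon$. We have also not considered asynchronous updating, a question raised in~\cite{CCT18}.

A second question is where the boundary between polylogarithmic and polynomial convergence lies. The succinct descriptions of our hard utilities alternate many times between substitutes and complements. How many rounds are needed for nested CES utilities of polynomial size, as a function of the depth of the nesting?

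\appendix
\section{Markets with Few Buyers}\label{app:few}

If no buyer orders more than the whole supply of a good, then the demand for that good is at most $m$, and the multiplicative weights method applies. This idea is from~\cite{GK96,PST95}. We include a proof in order to cover our objective and finite messages.

\begin{lemma}\label{lem:few}
For $0<\epsilon\le1$ and $T\ge1$, there is a protocol with $T$ rounds and $O(n\log(2mn/\epsilon))$-bit messages which finds an $\alpha$-optimal allocation and $\alpha$-optimal prices in every Eisenberg-Gale market, where $\alpha=1+7\epsilon+\frac{3m\ln n}{\epsilon T}$.
\end{lemma}
\begin{proof}
In round $t$, the price $p_j^t$ is proportional to $\exp\big(\frac\epsilon m\sum_{s<t}\tilde y_j^s\big)$, and $\|\bbp^t\|_1=1$. Here $\tilde y_j^s$ is the total reported demand for good $j$ in round $s$. Buyer $i$ chooses $\bbx_i^t$ to maximize $e_i\ln u_i(\bbx)-\inner{\bbp^t}{\bbx}$ over $[0,1]^n$. By Slater's condition, the constraints $x_j\le1$ have Lagrange multipliers $\bmu_i^t\ge0$. Thus $\bbx_i^t$ maximizes $e_i\ln u_i(\bbx)-\inner{\bbp^t+\bmu_i^t}{\bbx}$ over all $\bbx\ge0$, and $\inner{\bmu_i^t}{\bbx_i^t}=\|\bmu_i^t\|_1$. By homogeneity,
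\[
\inner{\bbp^t}{\bbx_i^t}+\|\bmu_i^t\|_1=e_i.
\]
The buyer reports $\bbx_i^t$ rounded down, and $\bmu_i^t$ rounded up, to multiples of $\frac\epsilon{mn}$. Call the latter report $\tilde\bmu_i^t$.

Let $\bar\bbx_i$, $\hat\bbp$ and $w$ be the averages over $t$ of $\bbx_i^t$, of $\bbp^t+\sum_i\tilde\bmu_i^t$, and of $\inner{\bbp^t}{\bby^t}$, respectively. Then $w\le1$ and $\|\hat\bbp\|_1\le2-w+\epsilon$. Averaging the buyer's optimality condition gives $e_i\ln u_i(\bbx)\le e_i\ln u_i(\bar\bbx_i)+\inner{\hat\bbp}{\bbx}-e_i$ for all $\bbx\ge0$. So $v_i(\hat\bbp)\le u_i(\bar\bbx_i)$.

Since $0\le\tilde y_j^t\le y_j^t\le m$, in round $t$ the sum of the unnormalized prices grows by the factor
\[
\sum_jp_j^t\exp(\epsilon\tilde y_j^t/m)\ \le\ \exp\big(\epsilon(1+\epsilon)\inner{\bbp^t}{\bby^t}/m\big).
\]
This sum is initially $n$. Hence $\lambda:=\epsilon+\max_j\frac1T\sum_t\tilde y_j^t$, which can be computed from the transcript, is at most $w+2\epsilon+\frac{m\ln n}{\epsilon T}$. Also $\sum_i\bar x_{ij}\le\lambda$ for all $j$. As $w(2-w)\le1$, we have $\lambda\|\hat\bbp\|_1\le\alpha$. By Lemma~\ref{lem:duality}, $\bar\bbx/\lambda$ and $\hat\bbp$ are $\alpha$-optimal.
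\end{proof}

\end{document}
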